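# Non-Hermitian skin effects and real-space exceptional points in any dimension: a generalized Bloch theorem for weakly disordered lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The open-boundary spectrum of a non-Hermitian lattice can differ completely from its Bloch spectrum, and beyond one dimension it can depend on the shape of the sample. We prove that a vanishingly weak random on-site potential removes this dependence from the density of states. For every connected finite-range model, in any dimension and with any number of bands, the density of states converges to the Laplacian of the minimized Ronkin function of the characteristic polynomial. This establishes the conjectured amoeba formula for weak bulk disorder. For all connected single-band models and generic multiband models, the disorder can be as small as $e^{-o(L)}$ in a sample of linear size $L$, and this range is optimal. The proof combines an inequality for stable polynomials with a convex problem over imaginary gauge fields. We deduce a necessary and sufficient condition for the spectral skin effect to survive weak disorder, and the exact fraction of eigenvalues that condenses at a real-space exceptional point. A long-range Su-Schrieffer-Heeger chain and a ladder model illustrate the results.

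## 1. Introduction

Non-Hermitian Hamiltonians describe lattices with gain, loss or non-reciprocal hopping, including photonic, acoustic and electrical systems [1, 2]. Their spectra can be very sensitive to boundaries. In the non-Hermitian skin effect, opening a periodic lattice moves an extensive number of eigenvalues and pushes the eigenstates to the edge [3]. Open boundaries can also create real-space exceptional points, whose order grows with the lattice [4]. A band theory for such systems should therefore predict the open-boundary spectrum from the Bloch Hamiltonian.

In one dimension this is done by the generalized Brillouin zone (GBZ) [3, 5], which rests on classical theorems for Toeplitz matrices [6–8]. Zhang et al. [9], building on [10], formulated a non-Hermitian generalized Bloch theorem in which Vieta's formulas determine a localization parameter $\alpha$. They used $\alpha=0$ to find models without skin effect and $\alpha=\pm\infty$ to find exceptional points. They left open the case of more than two characteristic roots of equal modulus, and the extension to higher dimensions. Even for chains, the multiband theory needs non-degeneracy assumptions [8], and the usual GBZ condition can fail without them [11, 12].

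Several approaches address higher dimensions. Wang, Song and Wang [13] proposed the amoeba formula, according to which the spectral potential is the minimum of a Ronkin function; see also [14]. Clean samples, however, have shape-dependent spectra [15] that need not obey this formula [16]. Numerical evidence suggests that weak perturbations restore it [13], and Xiong, Xing and Hu [16] conjectured this for models with zero net winding. To our knowledge there has been no proof. Szegő-type theorems require a non-vanishing symbol, so they do not apply inside a spectrum of positive area. The recent general results of [17] fix the multipole moments of the density of states and constrain its support, but do not determine it. Related random-matrix theorems treat dense perturbations of chains, which give the Bloch spectrum [18, 19], tridiagonal chains with local disorder [20, 21], and quantized tori with random potentials [22].

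Here we prove the amoeba formula for weak on-site disorder in every dimension, with no restriction on winding numbers or root degeneracies. Section 2 states and proves the theorem, with two lemmas deferred to the appendices. Section 3 gives the criterion for the skin effect and shows that the range of disorder strengths is optimal. Section 4 treats real-space exceptional points, and Section 5 relates the theorem to the GBZ method. The theorem concerns the distribution of eigenvalues. It does not describe individual eigenstates.

## 2. Generalized Bloch theorem with weak disorder

Consider a $d$-dimensional lattice with $S$ sites per cell and hopping range $M$. Sites are written $i=(x,a)\in\mathbb L=\mathbb Z^d\times\{1,\dots,S\}$. The distance between two sites is the sup-norm distance between their cells. The Hamiltonian is

$$\hat H=\sum_{x}\sum_{|n|_\infty\le M}\sum_{a,b}(t_n)_{ab}\,c^\dagger_{x,a}c_{x+n,b},\tag{1}$$

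with complex matrices $t_n$, and $H$ denotes its single-particle matrix. We write $A_{X,Y}$ for the submatrix of $A$ with rows $X$ and columns $Y$, and $A_X=A_{X,X}$. The open-boundary Hamiltonian of a finite sample $\Lambda\subset\mathbb L$ is $H_\Lambda$.

The Bloch Hamiltonian and characteristic polynomial are

$$h(z)=\sum_n t_nz^n,\qquad f(z,E)=\det\,(h(z)-E)=\sum_n\omega_n(E)z^n .\tag{2}$$

For a localization parameter $\alpha\in\mathbb R^d$, define

$$R_E(\alpha)=\frac1S\int_{[0,2\pi]^d}\frac{d^dk}{(2\pi)^d}\log|f(e^{\alpha+\mathrm ik},E)|,\qquad \Phi(E)=\inf_\alpha R_E(\alpha).\tag{3}$$

The Ronkin function $R_E$ is convex [23]. Mahler's inequalities [24] give

$$\Big|S R_E(\alpha)-\max_n\big(\log|\omega_n(E)|+\alpha\cdot n\big)\Big|\le C(d,S,M).\tag{4}$$

Since $\omega_0$ is a polynomial of degree $S$, the function $\Phi$ is locally integrable and is finite wherever $\omega_0\ne0$.

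We use the following definitions.

* $H$ is *connected* if every site can be reached from every other along arrows $i\to j$ with $i\ne j$ and $H_{ij}\neq0$. Otherwise the characteristic determinant factorizes over the strongly connected components for every on-site potential.
* $H$ is *regular* if $0$ is an interior point of $P=\operatorname{conv}\{n:\omega_n\not\equiv0\}$.
* Samples $\Lambda=\Lambda_L$, with $N=|\Lambda|$, have *linear size* $L$ if, whenever $m=o(L)$, only $o(N)$ of their sites lie within distance $m$ of $\mathbb L\setminus\Lambda$. An example is the set of cells in $L\Omega$, where $\Omega$ is any bounded non-empty open set whose boundary has measure zero.
* The *random potential* $V=\operatorname{diag}(v_i)$ has independent, identically distributed, real or complex entries with $|v_i|\le1$ and mean zero. For some $C_0,\kappa>0$ they satisfy $\mathbb P(|v_i-b|\le\varepsilon)\le C_0\varepsilon^\kappa$ for all $b\in\mathbb C$ and $\varepsilon>0$. The uniform law on $[-1,1]$ is an example. We put $\sigma^2=\mathbb E|v_i|^2>0$.

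A connected model with $S=1$ is always regular. For $S>1$ it is regular for generic values of its non-zero amplitudes. Indeed, the displacements of the simple cycles of the hopping graph modulo translations positively span $\mathbb R^d$, and each cycle contributes a distinct monomial in the amplitudes to $f$.

**Theorem.** *Let $H$ be connected, let $\Lambda_L$ have linear size $L$, and let $0<\delta_L\to0$. Assume that $\log(1/\delta_L)=o(L)$ if $H$ is regular, and that $\log(1/\delta_L)=o(\sqrt L)$ otherwise. Then, for every disc $\mathcal D\subset\mathbb C$,*

$$\mathbb E\int_{\mathcal D}\Big|\frac1N\log|\det(H_\Lambda+\delta_LV-E)|-\Phi(E)\Big|\,d^2E\longrightarrow0 .\tag{5}$$

*The normalized eigenvalue counting measure of $H_\Lambda+\delta_LV$ converges weakly, in probability, to*

$$\nu=\frac1{2\pi}\Delta\Phi .\tag{6}$$

Since $\delta_L$ may decay arbitrarily slowly, $\nu$ is also obtained by taking $L\to\infty$ first and $\delta\to0$ afterwards.

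The proof has five steps. Fix $E$ outside the finite set of zeros of the non-zero polynomials $\omega_n$, and put $A=H-E$ and $\delta=\delta_L$. Constants $C$ may depend on $H$, $E$ and the law of $v_i$. For a real function $\varphi$ on $\mathbb L$, the imaginary gauge transformation [25] is

$$(A^\varphi)_{ij}=e^{-\varphi_i}A_{ij}e^{\varphi_j}.$$

We call $\varphi$ *affine* if $\varphi(x,a)=\alpha\cdot x+c_a$. In that case $A^\varphi$ is translation invariant, and its symbol has determinant $f(e^{\alpha+\mathrm ik},E)$.

### 2.1. Upper bound

This step is standard. Take $\varphi=\alpha\cdot x$, let $b(k)$ be the symbol of $A^\varphi$, and put $Z=A^\varphi_\Lambda+\delta V$. Because $V$ is diagonal, $Z$ is similar to $A_\Lambda+\delta V$. For $\eta>0$,

$$\frac1N\log|\det Z|\le\frac1{2N}\operatorname{tr}\log(\eta^2+ZZ^\dagger)\longrightarrow\frac1{2S}\int\frac{d^dk}{(2\pi)^d}\operatorname{tr}\log(\eta^2+bb^\dagger).$$

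The convergence holds for polynomials in $ZZ^\dagger$, since the range is finite, $\delta\to0$ and the boundary has negligible volume. It extends to $\log(\eta^2+\cdot)$ by uniform approximation. Letting $\eta\to0$ and minimizing over $\alpha$ gives, uniformly in the realization of $V$,

$$\log|\det(A_\Lambda+\delta V)|\le N(\Phi(E)+o(1)).\tag{7}$$

### 2.2. From disorder to an optimization over gauges

Expanding in the independent, centred variables $v_i$ gives

$$\mathbb E|\det(A_\Lambda+\delta V)|^2=\sum_{I\subset\Lambda}(\sigma\delta)^{2|I|}|\det A_{\Lambda\setminus I}|^2 .\tag{8}$$

We bound this sum by Gurvits' capacity method [26]; related inequalities appear in [27, 28]. The version below has a loss per site that tends to zero with $\eta$.

**Lemma 1.** *For every $N\times N$ matrix $A$ and all $\beta,\eta>0$,*

$$\sum_I\beta^{2|I|}|\det A_{I^c}|^2\ \ge\ (1+\eta^2)^{-N}\inf_{\varphi\in\mathbb R^N}\det\big(\eta^2\beta^2+A^\varphi A^{\varphi\dagger}\big).\tag{9}$$

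*Proof.* A polynomial is called stable if it vanishes identically or has no zero with all variables in the open upper half-plane. Stability is preserved by identifying variables, differentiating, and substituting real values [29, Lemma 2.4]. By the Cauchy–Binet formula,

$$p_0(s,u)=\det\big(\beta^2\operatorname{diag}(s)+A\operatorname{diag}(u)A^\dagger\big)=\sum_{|I|=|J|}\beta^{2|I|}|\det A_{I^c,J^c}|^2\prod_{i\in I}s_i\prod_{j\notin J}u_j .$$

This polynomial is stable, because the matrix has positive definite imaginary part when all variables lie in the upper half-plane.

Obtain $p_l$ from $p_{l-1}$ by setting $s_l=u_l=y$ and differentiating at $y=0$. Each $p_l$ is stable, is affine in each variable, and has non-negative coefficients. The operation keeps the monomials containing exactly one of $s_l,u_l$. Only terms with $I=J$ survive all $N$ steps, so $p_N$ is the left side of (9).

Fix positive values of the variables with index greater than $l$. Then

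$$p_{l-1}=c_0+c_1s_l+c_2u_l+c_3s_lu_l,\qquad p_l=c_1+c_2.$$

Stability forces $c_0c_3\le c_1c_2$. Otherwise the zero $u_l=-(c_0+c_1s_l)/(c_2+c_3s_l)$ would lie in the upper half-plane whenever $s_l$ does. Hence

$$\inf_{y>0}\frac{p_{l-1}|_{s_l=\eta^2y,\,u_l=y}}{y}=\eta^2c_1+c_2+2\eta\sqrt{c_0c_3}\le(\eta\sqrt{c_1}+\sqrt{c_2})^2\le(1+\eta^2)\,p_l .$$

The numbers $\Gamma_l=\inf_{y_i>0}p_l(\eta^2y,y)/\prod_{i>l}y_i$ therefore satisfy $\Gamma_{l-1}\le(1+\eta^2)\Gamma_l$. Finally $\Gamma_N=p_N$, and the substitution $y_i=e^{2\varphi_i}$ shows that $\Gamma_0$ is the infimum in (9). ∎

Take $\beta=\sigma\delta$ and $\eta=\delta$, and define $\tau$ by $e^{-\tau}=\sigma\delta^2$. We may assume $\tau\ge1$. Then

$$\mathbb E|\det(A_\Lambda+\delta V)|^2\ge\exp\Big(2\inf_\varphi F_\Lambda(\varphi)-\delta^2N\Big),\tag{10}$$

where

$$\begin{aligned}F_\Lambda(\varphi)&=\tfrac12\log\det\big(e^{-2\tau}+A_\Lambda^\varphi A_\Lambda^{\varphi\dagger}\big)\\&=\tfrac12\log\sum_{I,J\subset\Lambda,\ |I|=|J|}|\det A_{\Lambda\setminus I,\Lambda\setminus J}|^2\,e^{2(\varphi(I)-\varphi(J)-\tau|I|)}\end{aligned}\tag{11}$$

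and $\varphi(I)=\sum_{i\in I}\varphi_i$. We must show that no gauge, however irregular, brings $F_\Lambda/N$ appreciably below $\Phi$.

### 2.3. Local bounds

The sum in (11) shows that $F_\Lambda$ is jointly convex in $(\varphi,\tau)$ and is unchanged by adding a constant to $\varphi$. Its term $I=J=\emptyset$ gives

$$F_\Lambda(\varphi)\ge\log|\det A_\Lambda|.\tag{12}$$

Let $\Lambda_1,\Lambda_2,\dots$ be disjoint subsets of $\Lambda$ with no hopping between them. Keep the terms in which $I$ and $J$ contain all remaining sites and $|I\cap\Lambda_l|=|J\cap\Lambda_l|$ for each $l$. These terms factorize, so

$$F_\Lambda(\varphi)\ge\sum_lF_{\Lambda_l}(\varphi)-\tau\,\Big|\Lambda\setminus\bigcup_l\Lambda_l\Big| .\tag{13}$$

Define the gradient $D\varphi(x)\in\mathbb R^d\oplus\mathbb R^{S-1}$ to have spatial components $\varphi(x+e_j,1)-\varphi(x,1)$ and intracell components $\varphi(x,a)-\varphi(x,1)$, $a\geq2$. The affine gauges are those with constant gradient, and every constant value occurs. Let $\operatorname{dist}(x)$ be the distance from the cell $x$ to $\mathbb L\setminus\Lambda$. There is an $s_0$, depending only on $H$, such that for all finite $\Lambda$

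$$\sum_{\operatorname{dist}(x)>s_0}|D\varphi(x)|\le C\big(F_\Lambda(\varphi)+C\tau|\Lambda|\big).\tag{14}$$

To prove this, take an arrow $i\to j$. The terms $(I,J)=(\{j\},\{i\})$ and $I=J=\{i,j\}$ give

$$F_{\{i,j\}}(\varphi)\ge(\varphi_j-\varphi_i)_+-C\tau.$$

Divide the arrows in $\Lambda$ into boundedly many classes, so that arrows in the same class are more than $M$ apart. Applying (13) to each class bounds $\sum_{i\to j}(\varphi_j-\varphi_i)_+$ by the right side of (14). By connectedness and periodicity, the two sites in any component of $D\varphi(x)$ are joined in both directions by paths of bounded length. Summing along these paths gives (14).

Next we need lower bounds on a cube that are linear in the gauge. Write $\square=\{1,\dots,\ell\}^d$, $Q=\square\times\{1,\dots,S\}$ and $\langle\xi,D\varphi\rangle=\sum_x\xi(x)\cdot D\varphi(x)$. Vectors in $\mathbb R^d$ are given zero intracell components.

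**Lemma 2.** *Let $\ell$ be sufficiently large and $1\le\tau\le\ell$.*

*(a) There is a field $\xi=\xi'+\xi''$ supported in $\square$, with spatial part $\xi'$ and intracell part $\xi''$, such that*

$$\sum_x\xi(x)=0,\qquad\|\xi'\|_1\le C\ell^{d+1}/\tau,\qquad\|\xi''\|_1\le C\ell^d/\tau,$$

*and, for all $\varphi$,*

$$F_Q(\varphi)\ge|Q|\Phi(E)-C\tau\ell^{d-1}+\langle\xi,D\varphi\rangle.\tag{15}$$

*(b) For each vertex $p$ of $P$ there is a field $\zeta_p$, supported within distance $C$ of $\square$ and with $\|\zeta_p\|_1\le C\ell^{d-1}$, such that for all $\varphi$*

$$F_Q(\varphi)\ge-C\ell^d+\langle p1_\square+\zeta_p,D\varphi\rangle.\tag{16}$$

The proof is in Appendix A. The fields paired with $D\varphi$ can be viewed as currents. Bound (15) has the correct constant term and no net current. Bound (16) has a poor constant term but carries a prescribed current, which we use to cancel residual currents near the boundary.

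### 2.4. From cubes to the sample

The patching below is similar in spirit to the variational theory of dimers, where the Ronkin function is a free energy [30]. We show that

$$\inf_\varphi F_\Lambda(\varphi)\ge N\big(\Phi(E)-o(1)-T_L(E)\big),\tag{17}$$

where $T_L\ge0$ and $\int_{\mathcal D}T_L\,d^2E\to0$ for every disc.

Put $\ell=\lceil K\tau\rceil$. Put $m=K^4\tau$ if $H$ is regular and $m=K^4\tau^2$ otherwise. By the hypothesis on $\delta$, we can let $K=K_L\to\infty$ so slowly that $m=o(L)$.

For any $y_0$, the cubes $Q+y$ with $y\in y_0+(\ell+M)\mathbb Z^d$ have no hopping between them. Apply (13) and average over $y_0$. Each site is uncovered for at most a fraction $dM/\ell$ of the offsets, so

$$F_\Lambda(\varphi)\ge(\ell+M)^{-d}\sum_{y\in\mathbb Z^d}F_{\Lambda\cap(Q+y)}(\varphi)-CN/K .\tag{18}$$

With $*$ denoting convolution on $\mathbb Z^d$, define

$$w_0(y)=\min\{1,(\operatorname{dist}(y)/m-1)_+\},\qquad w=(1-K^{-1})\,\ell^{-d}\,1_\square*w_0 .$$

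Both functions are $1/m$-Lipschitz and independent of $E$. Since $m=o(L)$, we have $S\sum_yw(y)=N(1-o(1))$. The fields $\xi'$ and $\xi''$ sum to zero and are supported in $\square$. Therefore

$$|w*\xi''|\le\frac{C\ell^{d+1}}{m\tau},\qquad w*\xi'=1_\square*g,\qquad |g|\le\frac{C\ell^2}{m\tau},\tag{19}$$

where $g=(1-K^{-1})\ell^{-d}\,w_0*\xi'$.

If $H$ is regular, the vertices of $P$ positively span $\mathbb R^d$. We can then choose $\lambda_p(y)\ge0$ with

$$\sum_p\lambda_p(y)\,p=-g(y),\qquad\sum_p\lambda_p(y)\le C|g(y)|\le C/K^2 .$$

If $H$ is not regular, put $\lambda_p=0$. In both cases $w+\sum_p\lambda_p\le1$ for large $L$. These weights vanish unless $\operatorname{dist}(y)\ge m-\ell$, and in that case $Q+y\subset\Lambda$.

Bound the term $y$ of (18) by a convex combination. Use the translate of (15) with weight $w(y)$, the translates of (16) with weights $\lambda_p(y)$, and (12) with the remaining weight. The parts that depend on $\varphi$ add up to $\langle r,D\varphi\rangle$, where

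$$r=w*\xi''+1_\square*\Big(g+\sum_p\lambda_p\,p\Big)+\sum_p\lambda_p*\zeta_p .$$

In the regular case the middle term vanishes and the last is at most $C\ell^{d-1}/K^2$. In the other case the last term vanishes and $|g|\le C/(K^2\tau)$. Together with (19), both cases give $|r|\le C\ell^d/(K^2\tau)$. Moreover $r$ is supported where $\operatorname{dist}(x)\ge m/2>s_0$. Thus, uniformly in $\varphi$,

$$F_\Lambda(\varphi)\ge N\big(\Phi-o(1)-T_L\big)-\frac{C}{K^2\tau}\sum_{\operatorname{dist}(x)>s_0}|D\varphi(x)|,\tag{20}$$

with

$$T_L(E)=\frac1{N\ell^d}\sum_y(1-w(y))\,\Big|\log|\det A_{\Lambda\cap(Q+y)}|\Big| .$$

If $F_\Lambda(\varphi)\ge N\Phi$, there is nothing to prove. Otherwise (14) bounds the gradient sum by $C\tau N$, and the last term of (20) is $O(N/K^2)$.

It remains to estimate $T_L$. For a finite set $X$, the polynomial $\det(E-H_X)$ is monic of degree $|X|$, with all roots in $|E|\le\|H\|$. Hence $\int_{\mathcal D}\big|\log|\det A_X|\big|\,d^2E\le C_{\mathcal D}|X|$. Since $\sum_y|\Lambda\cap(Q+y)|=N\ell^d$,

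$$\int_{\mathcal D}T_L\,d^2E\le C_{\mathcal D}\Big(1-\frac SN\sum_yw(y)\Big)\longrightarrow0.$$

This proves (17).

### 2.5. From the second moment to typical samples

**Lemma 3.** *Let $p$ be a non-zero polynomial that is affine in each of $v_1,\dots,v_N$, and let $X=\log|p(v)|$. Then $X$ is integrable, and for $0<\varepsilon\le1$*

$$\mathbb P(|X-\mathbb EX|\ge\varepsilon N)\le2e^{-c\varepsilon^2N},$$

*where $c>0$ depends only on the law of $v_i$.*

The proof is in Appendix B. We apply the lemma to $X=\log|\det(A_\Lambda+\delta V)|$. It suffices to prove (5) along some subsequence of any given subsequence, so we may assume that $T_L(E)\to0$ for almost every $E$. For such $E$, equations (7), (10) and (17) give

$$X\le N(\Phi+o(1))\quad\text{always},\qquad\mathbb Ee^{2X}\ge e^{2N(\Phi-o(1))}.$$

For fixed $\varepsilon\in(0,1]$ we also have

$$\mathbb Ee^{2X}\le e^{2N(\Phi-\varepsilon)}+e^{2N(\Phi+o(1))}\,\mathbb P\big(X\ge N(\Phi-\varepsilon)\big).$$

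It follows that $\mathbb P(X\ge N(\Phi-\varepsilon))\ge e^{-o(N)}$. By Lemma 3 this is possible for large $L$ only if $\mathbb EX\ge N(\Phi-2\varepsilon)$. Thus $\mathbb EX/N\to\Phi(E)$, and Lemma 3 gives $X/N\to\Phi(E)$ in probability.

As a function of $E$, the quantity $X/N$ is an average of functions $\log|E-E_j|$ with uniformly bounded $E_j$. It is therefore bounded in $L^2(\mathcal D)$ by a deterministic constant, and uniform integrability gives (5). Integrating against the Laplacian of a smooth test function gives (6). The limit is a probability measure because all eigenvalues stay in a fixed disc. ∎

## 3. Non-Hermitian skin effects and reciprocity

The periodic density of states $\nu_{\rm PBC}$ has potential $R_E(0)$. We say that a model has a *stable spectral skin effect* if $\nu\ne\nu_{\rm PBC}$. Let $W_j(E)$ be the winding number of $f(e^{\mathrm ik},E)$ along $k_j$, averaged over the other momenta. These are the net winding numbers used in [13, 16], which extend the one-dimensional invariant of [31, 32].

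**Corollary 1.** *A connected model has no stable spectral skin effect if and only if $W_1(E)=\dots=W_d(E)=0$ for almost every $E$. In particular, $\nu=\nu_{\rm PBC}$ whenever $f(z^{-1},E)=f(z,E)$.*

*Proof.* For large $|E|$ the coefficient $\omega_0$ dominates $f$, so $R_E$ is constant near $\alpha=0$ and $\Phi(E)=R_E(0)$. If $\nu=\nu_{\rm PBC}$, the difference of the two potentials agrees almost everywhere with a harmonic function, which must then vanish. Hence $\nu=\nu_{\rm PBC}$ exactly when $\alpha=0$ minimizes $R_E$ for almost every $E$.

When the other momenta are fixed, the Bloch energies swept out by $k_j$ have zero area. By Fubini's theorem, for almost every $E$ the function $f$ has no zero on almost every such circle. Jensen's formula and dominated convergence then give $S\,\partial_jR_E(0)=W_j(E)$. A convex function whose partial derivatives all exist at a point is minimal there exactly when they vanish. Finally, $f(z^{-1},E)=f(z,E)$ makes $R_E$ even, so that $0$ is a minimizer. ∎

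This extends the condition $\alpha=0$ of [9] to all dimensions. It also shows that in connected reciprocal models, the $\mathbb Z_2$ skin effect [32] and the geometry-dependent skin effect [15] leave no trace in the limiting density of states once the weak potential is added.

### 3.1. SSH chain with long-range couplings

The Su-Schrieffer-Heeger (SSH) chain of [9], with zero on-site energy and non-zero real amplitudes, has $f=E^2-q(z)$, where

$$q(z)=(t_0+t_{1R}z^{-1}+t_2z^{-2})(t_0+t_{1L}z+t_2z^2)=\sum_{n=-2}^2q_nz^n .$$

Here $q_{\pm2}=t_0t_2$ and $q_1\pm q_{-1}=(t_0\pm t_2)(t_{1L}\pm t_{1R})$.

The integral of the winding number of the curve $q(e^{\mathrm ik})$ over the plane is its signed area, $\pi\sum_nn q_n^2=\pi(q_1^2-q_{-1}^2)$. Vanishing winding therefore requires $q_1=\pm q_{-1}$. Conversely, in these two cases $q(e^{\mathrm ik})$ is a function of $\cos k$ or of $\sin k$, so the curve retraces itself and has zero winding. The stable spectral skin effect is thus absent exactly when

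$$(t_0^2-t_2^2)(t_{1L}^2-t_{1R}^2)=0.\tag{21}$$

The branches $t_0=t_2$ and $t_{1L}=t_{1R}$ were found in [9]. The two branches with opposite signs complete the list.

### 3.2. Ladder model and optimality of the disorder range

For $\gamma>0$, consider

$$h_\gamma(z)=\cosh\gamma\,(z_1+z_1^{-1})+\sinh\gamma\,(z_1-z_1^{-1})\,\sigma_x+\sum_{j=2}^d(z_j+z_j^{-1}),\tag{22}$$

where $\sigma_x$ is a Pauli matrix. For $d=1$ this is a ladder model of the type studied in [9]. It is connected and regular. In the eigenbasis of $\sigma_x$ it splits into two Hatano–Nelson models with opposite bias, as in the critical skin effect [33]. Its characteristic polynomial is reciprocal, so $\nu=\nu_{\rm PBC}$. The support of this measure reaches $|\operatorname{Im}E|=2\sinh\gamma$.

Take the cube $\{1,\dots,L\}^d$, and suppose that $0\le\delta_L\le e^{-cL}$ for some $c>0$. Put $\beta=\min(\gamma,c/4)$. Conjugation by $e^{\beta x_1\sigma_x}$ changes $h_\gamma$ into $h_{\gamma-\beta}$, and changes $\delta_LV$ into a matrix of norm at most $\delta_Le^{2\beta L}\to0$. The imaginary part of an eigenvalue is bounded by the norm of the anti-Hermitian part. Every eigenvalue therefore satisfies

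$$|\operatorname{Im}E|\le2\sinh(\gamma-\beta)+o(1),$$

and the density of states cannot converge to $\nu$.

Thus, in every dimension, the hypothesis $\log(1/\delta_L)=o(L)$ cannot be replaced by $\log(1/\delta_L)\le cL$ for any $c>0$. The theorem is also false without disorder.

## 4. Real-space exceptional points

At a real-space exceptional point, an extensive number of eigenvalues can coincide [4]. Such points were located in [9] by setting $\alpha=\pm\infty$. Our theorem identifies every energy at which a positive fraction of the eigenvalues condenses under weak disorder, and gives that fraction.

**Corollary 2.** *Let $H$ be connected. For each $n$ with $\omega_n\not\equiv0$, let $o_n$ be the order of vanishing of $\omega_n$ at $E_0$. Then*

$$\nu(\{E_0\})=\frac1S\min\Big\{\sum_n\lambda_no_n:\ \lambda_n\ge0,\ \sum_n\lambda_n=1,\ \sum_n\lambda_nn=0\Big\}.\tag{23}$$

*In particular, $E_0$ is an atom of $\nu$ if and only if $0\notin\operatorname{conv}\{n:\omega_n(E_0)\ne0\}$.*

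*Proof.* By (4) and linear programming duality,

$$S\Phi(E)=\max_\lambda\sum_n\lambda_n\log|\omega_n(E)|+O(1),$$

where $\lambda$ obeys the constraints in (23). Near $E_0$ we have $\log|\omega_n(E)|=o_n\log|E-E_0|+O(1)$. Since $\log|E-E_0|<0$, it follows that $\Phi(E)=\theta\log|E-E_0|+O(1)$, where $\theta$ is the right side of (23). The coefficient of this logarithmic singularity is the mass of the atom. ∎

Formula (23) also counts flat bands, so an atom alone does not imply a Jordan block. The following two examples are exceptional points.

First take the ladder $h=t_+z+t_-z^{-1}$, with all entries of $t_\pm$ non-zero and $\operatorname{tr}t_+=\det t_+=0$. This is one of the exceptional cases of [9]. Here $f$ has no positive powers of $z$, and $\omega_0=E^2-\operatorname{tr}(t_+t_-)$. By (23), $\nu$ is concentrated at $\pm\sqrt{\operatorname{tr}(t_+t_-)}$ with equal weights.

The weight can also be a fraction of one band. Consider the connected, regular chain

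$$h(z)=\begin{pmatrix}z+z^{-1}&z\\-1&0\end{pmatrix},\qquad f=-Ez^{-1}+E^2+(1-E)z .$$

At $E_0=0$ we have $(o_{-1},o_0,o_1)=(1,2,0)$, so $\nu(\{0\})=1/4$. For comparison, the clean chain with an even number $L$ of cells has characteristic determinant

$$\prod_{j=1}^{L/2}\Big(E^4+4E(1-E)\cos^2\frac{\pi j}{L+1}\Big),$$

which is the tridiagonal Toeplitz determinant with symbol $f$. Its kernel at $E=0$ is one-dimensional. It therefore has an exceptional point of order $L/2=N/4$, in agreement with (23).

## 5. Connection with the generalized Brillouin zone method

For a regular chain, write

$$f=\omega_{n_+}(E)\,z^{-n_-}\prod_{j=1}^{n_-+n_+}(z-z_j),\qquad|z_1|\le|z_2|\le\cdots.$$

As observed in [13], Jensen's formula shows that $R_E$ is minimal on the interval $\log|z_{n_-}|\le\alpha\le\log|z_{n_-+1}|$, and that

$$S\Phi(E)=\log|\omega_{n_+}(E)|+\sum_{j>n_-}\log|z_j(E)| .\tag{24}$$

Apart from finitely many energies, this function is harmonic wherever $|z_{n_-}|<|z_{n_-+1}|$. Hence $\nu$ is carried by those energies and by the set

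$$|z_{n_-}(E)|=|z_{n_-+1}(E)|,$$

which is the GBZ condition [5].

The theorem shows that (24) gives the weakly disordered density of states however many roots share a modulus. It applies when $f$ is reducible or has repeated factors, and when a symmetry invalidates the GBZ condition for the clean chain [11, 12]. In higher dimensions, the minimization in (3) replaces the ordering of roots. The bound (7) also holds for $\delta=0$, so $\Phi$ bounds the limiting potential of every clean geometry from above. Weak disorder attains this bound in every geometry.

## 6. Conclusions

We have proved that the open-boundary density of states of a connected finite-range lattice with a vanishing random potential is given by the amoeba formula, for any dimension, number of bands and sample shape. For regular models the result holds throughout the optimal range $\delta_L=e^{-o(L)}$. It yields an exact criterion for the stable spectral skin effect and exact weights for condensed eigenvalues. For the weakly disordered density of states, it answers both questions left open in [9].

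Several questions remain. We have not treated disorder confined to the boundary, or clean samples with a smooth boundary, both of which were studied numerically in [13]. For non-regular multiband models, we do not know whether $o(\sqrt L)$ can be improved to $o(L)$. The spatial profiles of the eigenstates require a separate argument.

## Appendix A. Proof of Lemma 2

Let $Q^\circ$ consist of the sites of $Q$ at distance greater than $M$ from $\mathbb L\setminus Q$, and let $\square^\circ$ be its set of cells. Then $|Q\setminus Q^\circ|\le C\ell^{d-1}$. Put

$$U=A^\varphi_{Q^\circ,Q},\qquad G(\varphi)=\tfrac12\log\det UU^\dagger .$$

Keeping only $I=Q\setminus Q^\circ$ in (11) and using Cauchy–Binet gives

$$F_Q(\varphi)\ge G(\varphi)-C\tau\ell^{d-1}.\tag{A.1}$$

The same expansion shows that $G$ is convex.

Suppose that $\varphi$ is affine with slope $\alpha$, and let $B=A^\varphi$ act on $\ell^2(\mathbb L)$. The rows of $B$ indexed by $Q^\circ$ are supported in $Q$, so $UU^\dagger=(BB^\dagger)_{Q^\circ}$. For each vector $u$ of an orthonormal eigenbasis of this matrix, Jensen's inequality gives

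$$\log\langle u,BB^\dagger u\rangle\ge\langle u,\log(BB^\dagger)u\rangle.$$

The right side is finite because $u$ has finite support and $\log|f|$ is integrable on the torus. Summing over the basis and evaluating the trace by Fourier transformation gives

$$G(\varphi)\ge|Q^\circ|R_E(\alpha)\ge|Q^\circ|\Phi(E)\qquad\text{for affine }\varphi.\tag{A.2}$$

**Part (a).** By (14) with $\Lambda=Q$, the function $F_Q$ tends to infinity on the space of affine gauges modulo constants. It therefore has a minimizer $\varphi_*$ on that space. By (A.1) and (A.2),

$$F_Q(\varphi_*)\ge|Q|\Phi-C\tau\ell^{d-1}\ge-C\ell^d .$$

The vector $\rho=\nabla_\varphi F_Q(\varphi_*)$ is orthogonal to every affine gauge, including $\varphi_*$. Convexity then gives

$$F_Q(\varphi)\ge F_Q(\varphi_*)+\rho\cdot\varphi\qquad\text{for all }\varphi.\tag{A.3}$$

Normalize the terms of (11) at $\varphi_*$ to a probability distribution on pairs $(I,J)$, and denote its mean by a bar. Then

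$$\rho=\overline{1_I-1_J},\qquad\partial_\tau F_Q=-\overline{|I|},\qquad\|\rho\|_1\le2\,\overline{|I|}.$$

Apply joint convexity between the points $(\varphi_*,\tau)$ and $(0,0)$. Since $\rho\cdot\varphi_*=0$,

$$F_Q(\varphi_*)+\tau\,\overline{|I|}\le\tfrac12\log\det(1+A_QA_Q^\dagger)\le C\ell^d .$$

Hence $\|\rho\|_1\le C\ell^d/\tau$.

Let $x_0=(1,\dots,1)$. Since $\rho$ sums to zero,

$$\rho\cdot\varphi=\sum_{x,a}\rho(x,a)\big[\varphi(x,a)-\varphi(x,1)\big]+\sum_{x,a}\rho(x,a)\big[\varphi(x,1)-\varphi(x_0,1)\big].$$

The first sum is $\langle\xi'',D\varphi\rangle$ with $\|\xi''\|_1\le\|\rho\|_1$. In the second, expand each difference along a monotone lattice path in $\square$. This gives $\langle\xi',D\varphi\rangle$ with $\|\xi'\|_1\le d\ell\|\rho\|_1$. Testing on affine gauges shows that $\sum_x\xi(x)=0$. Now (A.3) gives (15).

**Part (b).** Since $p$ is a vertex of $P$ and $\omega_p(E)\ne0$, we can fix $\alpha$, independently of $\ell$ and $\tau$, such that

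$$|\omega_p|e^{\alpha\cdot p}>\sum_{n\ne p}|\omega_n|e^{\alpha\cdot n}.$$

Then $f$ has no zero on the corresponding torus, and its winding vector is $p$. Thus $S\nabla R_E(\alpha)=p$. Put $\varphi_0=\alpha\cdot x$. The operator $B=A^{\varphi_0}$ has a bounded inverse.

Evaluate $U$ at $\varphi_0$ and put $Y=U^\dagger(UU^\dagger)^{-1}$, so that $\|Y\|\le\|B^{-1}\|$. The derivative of $G$ at $\varphi_0$ in the direction $\psi$ is

$$G'(\psi)=\sum_{i\in Q^\circ}\sum_j\operatorname{Re}(B_{ij}Y_{ji})\,(\psi_j-\psi_i).\tag{A.4}$$

Regard $Y$ as a map into $\ell^2(\mathbb L)$, and let $\iota$ be the inclusion of $\ell^2(Q^\circ)$. Since $UY=1$, the non-zero rows of $BY-\iota$ lie outside $Q^\circ$ and within distance $M$ of $Q$. Therefore

$$Y-B^{-1}\iota=B^{-1}(BY-\iota)$$

has bounded norm and rank $O(\ell^{d-1})$. Its trace norm is thus $O(\ell^{d-1})$.

The pairs $(i,j)$ at distance at most $M$ split into boundedly many matchings of rows with columns. Along a matching, the sum of the absolute values of the entries of a matrix is at most its trace norm. Also, each difference $\psi_j-\psi_i$ is a signed sum of boundedly many nearby components of $D\psi$. Replacing $Y$ by $B^{-1}$ in (A.4) therefore changes it by $\langle\zeta,D\psi\rangle$, where $\zeta$ is supported within distance $C$ of $\square$ and $\|\zeta\|_1\le C\ell^{d-1}$.

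After this replacement, (A.4) is the sum over $\square^\circ$ of the translates of

$$\sum_{i\text{ in cell }0}\ \sum_j\operatorname{Re}\big(B_{ij}(B^{-1})_{ji}\big)(\psi_j-\psi_i)=\langle\chi,D\psi\rangle,$$

where $\chi$ is a fixed field of finite support. Let $\psi$ be affine with slope $\alpha'$, and let $b_s$ be the symbol of $A^{\varphi_0+s\psi}$. The left side then equals

$$\operatorname{Re}\int\frac{d^dk}{(2\pi)^d}\operatorname{tr}\big(b_0^{-1}\,\partial_sb_s|_{s=0}\big)=S\,\partial_sR_E(\alpha+s\alpha')|_{s=0}=p\cdot\alpha'.$$

Hence $\sum_x\chi(x)=p$. The field $1_{\square^\circ}*\chi$ is bounded and equals $p1_\square$ except on $O(\ell^{d-1})$ cells near the faces. We conclude that $G'(\psi)=\langle p1_\square+\zeta_p,D\psi\rangle$, with $\zeta_p$ as stated.

Finally, convexity gives $G(\varphi)\ge G(\varphi_0)-G'(\varphi_0)+G'(\varphi)$. Here $G(\varphi_0)\ge-C\ell^d$ by (A.2), and $|G'(\varphi_0)|\le C\ell^d$. With (A.1) and $\tau\le\ell$, this proves (16). ∎

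## Appendix B. Proof of Lemma 3

For $(a,b)\ne(0,0)$, put

$$Y=\log|a+bv|-\mathbb E\log|a+bv|.$$

If $b=0$ or $|a/b|\ge2$, then $|Y|\le\log3$. Otherwise $\log|v+a/b|\le\log3$ and $\mathbb P(\log|v+a/b|\le-s)\le C_0e^{-\kappa s}$. Thus $Y$ is centred and has exponential tails, uniformly in $(a,b)$. There are therefore constants $C,\lambda_0>0$ such that

$$\mathbb Ee^{\lambda Y}\le e^{C\lambda^2}\qquad(|\lambda|\le\lambda_0).\tag{B.1}$$

The same estimates give $\mathbb E\log|a+bv|\ge\log\max(|a|,|b|)-C$. Induction on the number of variables then shows that $X$ is integrable.

Reveal $v_1,\dots,v_N$ in order. Since $p$ is affine in $v_i$, the $i$th martingale increment of $X$ is an average, over $v_{i+1},\dots,v_N$, of variables of the form $Y$. By Jensen's inequality it satisfies (B.1) conditionally on $v_1,\dots,v_{i-1}$. Hence

$$\mathbb Ee^{\lambda(X-\mathbb EX)}\le e^{C\lambda^2N}\qquad(|\lambda|\le\lambda_0).$$

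Markov's inequality, with $\lambda$ a small constant multiple of $\pm\varepsilon$, completes the proof. ∎
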